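\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Est}{\mathrm{Est}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\avg}{avg}

\title{Charging Sampling Error to the Optimum:\\ Approximation Schemes for Multidimensional Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Multidimensional Scaling we are given dissimilarities $d_{ij}$ between $n$ objects, and we look for points $x_1,\dots,x_n\in\R^k$ that minimize $\sum_{i<j}\big|d_{ij}-\|x_i-x_j\|\big|^p$. For the line, Dhamdhere~\cite{Dha04} gave an $O(\log n)$-approximation in 2004 and asked for a polynomial-time approximation scheme (PTAS). Recently, Anderson, Bakshi and Hopkins~\cite{ABH25} obtained a scheme with \emph{additive} error $\eps\sum d_{ij}^2$ for $p=2$ and every fixed $k$.

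We answer Dhamdhere's question with a deterministic PTAS on the line for every fixed $p\ge1$. For every fixed $k$ and $1\le p\le2$, we give a $(1+\eps)$-approximation that runs in quasi-polynomial time on polynomially bounded integer inputs. This range of $p$ is tight: for $p>2$ and $k\ge4$, a constant-factor approximation would give one for Min-UnCut. Our algorithms carry over to geometry the preclustering principle of Cohen-Addad, Lee, Li and Newman~\cite{CLLN23}, by which the additive error of a method for dense instances is charged to the optimum.
\end{abstract}

\section{Introduction}

Multidimensional Scaling (MDS) draws a set of objects as points in a low-dimensional space so that distances in the drawing reproduce given dissimilarities. It goes back to Torgerson~\cite{Tor52} and Kruskal~\cite{Kru64}, and it is a standard tool in psychometrics, data visualization and graph drawing. The input is a set $V=[n]$ and an integer $d_{ij}=d_{ji}\in[0,\Delta]$ for every pair. The triangle inequality is not assumed, and rational inputs can be scaled to integers. The goal is to find $x\in(\R^k)^V$ minimizing
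\[
\cost(x)=\sum_{i<j}\big|\,d_{ij}-\|x_i-x_j\|\,\big|^p ,
\]
where $\|\cdot\|$ is the Euclidean norm. We write $\opt$ for the minimum. For $p=2$ the objective is called the \emph{raw stress}, and the problem is also known as $k$-Euclidean Metric Violation.

Cayton and Dasgupta~\cite{CD06} showed that the problem is NP-hard already on the line. Dhamdhere~\cite{Dha04} gave an $O(\log n)$-approximation for $k=1$. His algorithm fixes every point's distance to a pivot and chooses the sides by solving a cut problem. He left open whether there is a PTAS. Anderson, Bakshi and Hopkins~\cite{ABH25} returned to this question. Using the Sherali-Adams hierarchy and correlated rounding, they find in polynomial time an embedding of cost $\opt+\eps\sum d_{ij}^2$, for $p=2$ and any fixed $k$. To our knowledge, no constant-factor approximation was known on the line, and no nontrivial multiplicative guarantee was known for $k\ge2$.

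The two kinds of guarantee differ most when the data can be drawn well. In that case $\opt$ is far smaller than $\sum d_{ij}^2$, and the additive term dominates. We remove this term.

\subsection{Our Results}

Throughout, $k$ and the rational number $p\ge1$ are fixed.

\begin{theorem}[Main Result]\label{thm:line}
For $k=1$, every $p\ge1$ and every $\eps>0$, there is a deterministic $(1+\eps)$-approximation algorithm for MDS with running time $n^{\poly(1/\eps)}\cdot\poly(\log\Delta)$.
\end{theorem}

\begin{theorem}\label{thm:high}
For every $k$, every $p\in[1,2]$ and every $\eps>0$, there is a deterministic $(1+\eps)$-approximation algorithm for MDS with running time $\exp\big(\poly(\log(n\Delta)/\eps)\big)$.
\end{theorem}

Min-UnCut asks for a two-coloring of a graph with as few monochromatic edges as possible.

\begin{theorem}\label{thm:hard}
For every $k\ge4$ and $p>2$, there is a polynomial-time reduction from Min-UnCut to MDS with $\Delta\le\poly(n)$ that turns an $\alpha$-approximation for MDS into an $O(\alpha)$-approximation for Min-UnCut.
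\end{theorem}

Min-UnCut has no constant-factor approximation under the Unique Games Conjecture~\cite{KKMO07}. A recent preprint~\cite{OAI26} shows that every constant factor is NP-hard, even on simple unweighted graphs. By that result, Theorem~\ref{thm:high} does not extend to any $p>2$ unless NP has quasi-polynomial time algorithms.

For $k\ge2$ our scheme is not a PTAS. Whether polynomial time is possible there remains open, as does the case $p>2$ in dimensions two and three.

The algorithms have three ingredients.
\begin{enumerate}
\item A \emph{prepositioning} step determines each point's distance from a pivot, with a total error that $\opt$ can pay for.
\item Points are placed against a sampled \emph{surrogate} for the points not yet placed. A small penalty in the surrogate absorbs the sampling error, so that this error is proportional to $\opt$.
\item The surrogates have short descriptions, which we enumerate. On the line, $O(\log n)$ bits describe all of them.
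\end{enumerate}

\subsection{Our Techniques}

\paragraph{The High-Level Approach}
Our starting point is the work of Cohen-Addad, Lee, Li and Newman~\cite{CLLN23} on Correlation Clustering. Their rounding has a small additive error on every pair that it handles. They first precluster the instance so that only $O(\opt)$ pairs are undecided, and then the error is a small fraction of $\opt$. We follow this principle, but not their algorithm. Our additive-error tool is exhaustive sampling~\cite{AKK99}: we sample a few \emph{anchors}, guess their positions in an optimal embedding, and estimate costs from them.

In a continuous problem, a pair is not simply decided or undecided. We therefore measure how far a point may move, and make it pay for moving in proportion to the sampling error that the move can cause.

\paragraph{Placing Points against a Surrogate}
Suppose we place the points one at a time. Each point minimizes its cost against the points already placed and the \emph{optimal} positions of the remaining ones. The result is then optimal; this hybrid argument is familiar from dense constraint satisfaction~\cite{MS08}. We replace the unknown second term by an estimate from the anchors. If we try a position at distance $\delta$ from the optimal one, the estimate has a small error proportional to $\delta^p$, and $\delta$ is not bounded in terms of $\opt$. So we add a penalty that grows faster than this error but is cheap at the optimal position.

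\paragraph{One Bit per Anchor}
On the line, prepositioning fixes a point up to a reflection and a small displacement. We place points in order of their distance from the pivot. A reflection then changes the distance to every later point by about the same amount, so a uniform sample of the later points detects it. We need $O(\log n)$ samples of constant size, one for each scale of the number of remaining points. For all but constantly many of these samples, it is enough to guess on which side of the pivot each anchor lies.

\paragraph{The Threshold at $p=2$}
In higher dimension, no small sample serves all points. If the points lie near a hyperplane, reflecting one of them changes its distance to a point at distance $t$ by only about $1/t$, so nearby points matter most. We therefore cut the instance by a sphere of random radius and recurse. Two points on opposite sides, at distances $g$ and $g'$ from the sphere, interact with strength at most about $(g+g')^{-p}\le(gg')^{-p/2}$. For $p\le2$, the average of $g^{-p/2}$ over the radius is at most logarithmic, and importance sampling handles the cut. For $p>2$, long chains of points act as insulated wires, from which we can build any graph.

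\subsection{Further Related Work}

For the maximum error on the line, H\aa stad, Ivansson and Lagergren~\cite{HIL03} gave a $2$-approximation. The Kamada-Kawai objective, which measures relative errors, has algorithms with additive guarantees~\cite{DHKLU21,BCHJL25}. Tree metrics can be fitted within a constant factor of the minimum total error~\cite{CDKPT21}. Additive schemes were turned into multiplicative ones for ranking and other dense problems in~\cite{KS07,KS09}. Our importance sampling uses sensitivities and well-conditioned bases in the manner of~\cite{DDHKM09,LS10}. Our choice of sphere follows the usual proof of geometric separator theorems~\cite{Har11}.

\section{Overall Framework}

We now state the technical results and derive Theorems~\ref{thm:line} and~\ref{thm:high} from them. They are proved in Sections~\ref{sec:pre}, \ref{sec:line} and~\ref{sec:high}.

The notations $O(\cdot)$ and $\poly(\cdot)$ hide dependence on $k$ and $p$ only. We assume $\eps<1/2$ and $\Delta\ge1$, and set $d_{ii}=0$. Let $c_{ij}(x,y)=\big|d_{ij}-\|x-y\|\big|^p$, and let $\cost_Z$ be the cost of the pairs inside $Z\subseteq V$.

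Instances with $\opt=0$ are solved exactly. On the line we try each point $c$ as an endpoint and set $x_i=d_{ci}$. In general we factor the Gram matrix, and the coordinates may involve square roots. So we assume $\opt>0$. We treat roots and powers as exact. They are used only to choose among finitely many candidates, and the lower bounds on $\opt$ in Section~\ref{sec:pre} show that polynomially many bits of precision suffice.

For every $\gamma\in(0,1]$ there is $C_\gamma=O(\gamma^{1-p})$, with $C_\gamma\ge1$, such that
\begin{equation}\label{eq:basic}
\big||a+b|^p-|a|^p\big|\le\gamma|a|^p+C_\gamma|b|^p\qquad\text{for all }a,b\in\R.
\end{equation}
Indeed, the left side is at most $p|b|(|a|+|b|)^{p-1}$, and one distinguishes whether $|b|$ is below a small constant times $\gamma|a|$.

Each point $i$ will have a finite set $G_i$ of allowed positions. We compare with an unknown, nearly optimal \emph{benchmark} $z$ with $z_i\in G_i$. Its \emph{residuals} are $r_{ij}=d_{ij}-\|z_i-z_j\|$.

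\begin{definition}
For $i\notin F\subseteq V$, let $U_{i,F}(x)=\sum_{j\in F}c_{ij}(x,z_j)$. A function $\Phi$ on $G_i$ is a \emph{surrogate} for $(i,F)$ with error $\err$ if
\[
U_{i,F}(x)-U_{i,F}(z_i)\le\Phi(x)-\Phi(z_i)+\err\qquad\text{for every }x\in G_i .
\]
\end{definition}

The condition is one-sided: a surrogate may overcharge a move as much as it likes.

\begin{theorem}[Prepositioning on the Line]\label{thm:pre}
Let $k=1$ and $\eta\in(0,1)$. In polynomial time we can list $O(n\log(n\Delta))$ choices of labels $a_i\ge0$ and sets $G_i\subset\R$ of size $O(n/\eta)$. For one of these choices there is a benchmark $z$ such that, with $\sigma_i=\big||z_i|-a_i\big|$,
\[
\cost(z)\le(1+O(\eta))\,\opt\qquad\text{and}\qquad n\sum_i\sigma_i^p\le2\,\opt .
\]
\end{theorem}

\begin{theorem}[Surrogates on the Line]\label{thm:sur}
Take the good choice in Theorem~\ref{thm:pre}, and number the points so that $a_1\le\dots\le a_n$. We can list $n^{\poly(1/\eta)}$ tuples $(\Phi_1,\dots,\Phi_n)$, in polynomial time each. In one of them, every $\Phi_i$ is a surrogate for $(i,\{i+1,\dots,n\})$, and the errors sum to $O(\eta)\,\opt$.
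\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
For every choice and every tuple, and for $i=1,\dots,n$ in turn, let $y_i\in G_i$ minimize $P_i+\Phi_i$, where $P_i(x)=\sum_{j<i}c_{ij}(x,y_j)$. Output the cheapest embedding found.

Consider the good choice and tuple, and let $H^i=(y_1,\dots,y_i,z_{i+1},\dots,z_n)$. Writing $U_i=U_{i,\{i+1,\dots,n\}}$, we have
\begin{align*}
\cost(H^i)-\cost(H^{i-1})&=(P_i+U_i)(y_i)-(P_i+U_i)(z_i)\\
&\le(P_i+\Phi_i)(y_i)-(P_i+\Phi_i)(z_i)+\err_i\;\le\;\err_i .
\end{align*}
Summing gives $\cost(y)\le\cost(z)+O(\eta)\opt$. Take $\eta$ to be a small constant times $\eps$.
\end{proof}

In higher dimension all points use the same grid. Let $\Lambda=\log(n\Delta/\eps)$.

\begin{lemma}\label{lem:grid}
We can construct a grid $G\subset\R^k$ whose spacing $\xi$, diameter and size lie between $e^{-O(\Lambda)}$ and $e^{O(\Lambda)}$, such that $n^2\xi^p\le\opt$ and some benchmark $z\in G^V$ has $\cost(z)\le(1+O(\eps))\opt$.
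\end{lemma}

For this benchmark, put $W(Z)=\cost_Z(z)+|Z|^2\xi^p$.

\begin{theorem}[Splitting]\label{thm:split}
Let $p\le2$. There is a constant $\beta_0>0$ with the following property. Given $\eta\in(0,1)$ and $Z\subseteq V$ with $|Z|\ge2$, in time $\exp(\poly(\Lambda/\eta))$ we can list tuples $(Z_1,Z_2,(\Phi_i)_{i\in Z_1})$, where $Z_1,Z_2$ partition $Z$ and each has size at least $\beta_0|Z|$. In one of them, every $\Phi_i$ is a surrogate for $(i,Z_2)$, and the errors sum to at most $\eta W(Z)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
The procedure $\mathrm{Solve}(Z,\varphi)$ receives a table $\varphi_i:G\to\R$ for each $i\in Z$. Its objective is $\val(y)=\cost_Z(y)+\sum_{i\in Z}\varphi_i(y_i)$. If $|Z|=1$, it minimizes the table. Otherwise, for each tuple from Theorem~\ref{thm:split} it computes
\[
y^1=\mathrm{Solve}\big(Z_1,(\varphi_i+\Phi_i)_{i\in Z_1}\big),\qquad
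y^2=\mathrm{Solve}\Big(Z_2,\big(\varphi_j+\textstyle\sum_{i\in Z_1}c_{ij}(y^1_i,\cdot)\big)_{j\in Z_2}\Big),
\]
and it returns the pair $(y^1,y^2)$ of least value.

Let $h(Z)=\lceil\ln|Z|/\beta_0\rceil$, so that $h(Z_1),h(Z_2)\le h(Z)-1$. We show by induction that, for all tables, the output has value at most $\val(z|_Z)+h(Z)\eta W(Z)$. Consider the good tuple. The surrogate property and the guarantee of the first call give
\[
\val(y^1,z|_{Z_2})\le\val(z|_Z)+\eta W(Z)+h(Z_1)\eta W(Z_1).
\]
The objective of the second call differs from $\val(y^1,\cdot)$ by a constant, so
\[
\val(y^1,y^2)\le\val(y^1,z|_{Z_2})+h(Z_2)\eta W(Z_2).
\]
Since $W(Z_1)+W(Z_2)\le W(Z)$, the induction is complete.

Run $\mathrm{Solve}(V,0)$ with $\eta=\eps/(1+h(V))$. As $W(V)=O(\opt)$, the output costs $(1+O(\eps))\opt$. The recursion has depth $O(\log n)$, which gives the stated running time.
\end{proof}

\section{Prepositioning}\label{sec:pre}

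\paragraph{The Line}

\begin{proof}[Proof of Theorem~\ref{thm:pre}]
First, $\opt\ge4^{-p}$. Otherwise all residuals of an optimal embedding are below $1/4$ in absolute value. Translate it so that $x_1=0$, and round each $x_i$ to the nearer of $\pm d_{1i}$. The new residuals are integers of absolute value below $3/4$, so $\opt=0$. Also $\opt\le n^2\Delta^p$. Hence there are $O(\log(n\Delta))$ candidates for the power of two $u$ with $n^2u^p\le\opt<n^2(2u)^p$.

For each candidate $u$ and each \emph{pivot} $c\in V$, we list
\[
a_i=d_{ci},\qquad G_i=\{\pm(a_i+t\eta u):t\in\mathbb{Z},\ |t|\le4n/\eta\}.
\]
Let $x^*$ be optimal. Choose $c$ so that the pairs containing it cost at most $2\opt/n$, and translate so that $x^*_c=0$. Then $\sum_i\big||x_i^*|-a_i\big|^p\le2\opt/n$. In particular, $\big||x_i^*|-a_i\big|\le4nu$.

Obtain $z_i$ from $x^*_i$ by keeping its sign and rounding $|x^*_i|-a_i$ toward zero to a multiple of $\eta u$. Then $z_i\in G_i$ and the bound on $\sum\sigma_i^p$ holds. Every residual changes by at most $2\eta u$, so Minkowski's inequality gives $\cost(z)^{1/p}\le(1+2\eta)\opt^{1/p}$.
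\end{proof}

\paragraph{The Grid}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
We use two classical facts. By Menger's theorem~\cite{Men31}, $d$ embeds isometrically in $\R^k$ if its restriction to every set of at most $k+3$ points does. By Schoenberg's criterion~\cite{Sch35}, a set with a base point $0$ embeds if and only if the matrix $M_{ij}=d_{0i}^2+d_{0j}^2-d_{ij}^2$ is positive semidefinite of rank at most $k$.

Since $\opt>0$, the criterion fails for some such matrix $M$ of order at most $k+2$. Its eigenvalues are $O(\Delta^2)$ in absolute value, and the product of the nonzero ones is a nonzero integer. So each nonzero eigenvalue has absolute value $\Omega(\Delta^{-2k-2})$. Hence $M$ is at spectral distance $\Omega(\Delta^{-2k-2})$ from every positive semidefinite matrix of rank at most $k$. An embedding whose residuals are at most $t\le1$ in absolute value gives such a matrix at distance $O(t\Delta)$. Therefore $\opt^{1/p}\ge L$ for an explicit $L=\Omega(\Delta^{-2k-3})$.

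As $\opt\le n^2\Delta^p$, an optimal embedding has diameter at most $2n^2\Delta$. Take the grid of spacing $\xi=\eps L/n^2$ in a cube of side $O(n^2\Delta)$, and round an optimal embedding to it. Minkowski's inequality bounds the cost.
\end{proof}

\paragraph{Balanced Labels}
In higher dimension we preposition every set $Z$ that occurs in the recursion. The labels must again approximate distances from a pivot, and they must also allow a balanced cut.

\begin{lemma}\label{lem:labels}
There is a constant $\beta_0>0$ such that, for every $Z$ with $N=|Z|\ge2$, we can list $O(N\Lambda)$ choices of a pivot $c\in Z$, a radius $\rho\in[\xi,e^{O(\Lambda)}]$ and labels $(a_i)_{i\in Z}$, one of which has the following properties.
\begin{enumerate}
\item At least $\beta_0N$ labels are at most $\rho$, and at least $\beta_0N$ labels are at least $2\rho$.
\item The numbers $\sigma_i=\big|a_i-\|z_i-z_c\|\big|$ satisfy $N\sum_{i\in Z}\sigma_i^p=O(W(Z))$.
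\end{enumerate}
\end{lemma}

\begin{proof}
For each $c$ and each power of two $\rho$ in the range, we list two labelings. The first is $a_i=d_{ci}$. The second adds $2\rho$ to the $\lfloor N/2\rfloor$ largest of these labels.

Let $b$ be a constant such that a ball of radius $13$ in $\R^k$ can be covered by $b$ balls of radius $1/2$. Put $\beta_0=1/(4b)$, $K=\beta_0^{-2}$ and $u=(W(Z)/N^2)^{1/p}\ge\xi$. Let $t$ be the least radius of a ball containing at least $2\beta_0N$ of the points $z_i$, $i\in Z$. By averaging, some $c$ in this ball has
\[
\sum_{i\in Z}|r_{ci}|^p\le\frac{W(Z)}{\beta_0N}=\frac{Nu^p}{\beta_0}.
\]
Thus at most $\beta_0N$ points have $|r_{ci}|>Ku$. Choose $\rho$ with $2t+Ku\le\rho<2(2t+Ku)$. Then at least $\beta_0N$ points have $d_{ci}\le\rho$.

If $t\ge Ku$, take the first labeling. A point with $d_{ci}<2\rho$ and $|r_{ci}|\le Ku$ lies within distance $13t$ of $z_c$. By the minimality of $t$, there are fewer than $b\cdot2\beta_0N=N/2$ such points. So at least $N/4$ labels are at least $2\rho$. Here $\sigma_i=|r_{ci}|$, which gives the second property.

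If $t<Ku$, take the second labeling. The first property is immediate. The second follows from $\sigma_i\le|r_{ci}|+2\rho\le|r_{ci}|+12Ku$.
\end{proof}

\section{Sampling Procedure on the Line}\label{sec:line}

This section proves Theorem~\ref{thm:sur}. We use parameters $\gamma,\theta,\beta\in(0,1/2]$ and $m\in\mathbb{N}$, chosen in this order, where $\beta=2^{1-b}$ for an integer $b$. Each of $1/\gamma,1/\theta,1/\beta,m$ will be $\poly(1/\eta)$. We set $\sgn(0)=1$ and $\Phi_n=0$.

\subsection{Anchors and Surrogates}

For $i<n$, let $F_i=\{i+1,\dots,n\}$ and $f_i=n-i$. Call $i$ \emph{inner} if $f_i>\theta n$, and \emph{outer} otherwise. Let $f_i'$ be $f_i$ with all but its $b$ leading binary digits set to zero, and let $F'_i$ consist of the last $f_i'$ points. Then $F_i'\subseteq F_i$ and $f_i'\ge(1-\beta)f_i$. There are $O(2^b\log n)$ distinct sets $F'_i$, and the inner points use only $O(2^b\log(2/\theta))$ of them.

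Let $Q=(2^b)!\cdot2^{\lceil\log_2n\rceil}$, which every $f_i'$ divides. A \emph{seed} is a sequence $u_1,\dots,u_m\in\{0,\dots,Q-1\}$. It defines the multiset of anchors
\[
S_i=\{\,n-(u_l\bmod f_i'):l\in[m]\,\}.
\]
For a uniform seed, $S_i$ consists of $m$ independent uniform elements of $F'_i$. We do not need independence between different $i$.

For $j\in S_i$, let $\hat z_j=z_j$ if $i$ is inner, and $\hat z_j=\sgn(z_j)a_j$ if $i$ is outer. Define
\begin{equation}\label{eq:phi}
\Phi_i(x)=(1+\eta)f_i\cdot\avg_{j\in S_i}c_{ij}(x,\hat z_j)\;+\;\eta n\,\big||x|-a_i\big|^p .
\end{equation}
To list these functions, we enumerate the seed, a sign for every anchor, and an element of $G_j$ for every anchor $j$ of an inner point. The number of possibilities is
\[
Q^m\cdot2^{O(m2^b\log n)}\cdot(n/\eta)^{O(m2^b\log(2/\theta))}=n^{\poly(1/\eta)}.
\]
It remains to show that some seed makes \eqref{eq:phi} a surrogate with small total error.

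\subsection{Analysis for a Fixed Seed}

Call a seed \emph{regular} if, for every inner $i$ and every interval $I$, the fractions of $j\in S_i$ and of $j\in F_i$ with $z_j\in I$ differ by at most $\gamma$. Fix a regular seed and a point $i<n$, and drop the index $i$ from $F,f,S$ and $r_{ij}$. Let $\chi=1$ if $i$ is outer and $\chi=0$ otherwise. Put
\begin{gather*}
\bar r^p=\avg_F|r_j|^p+\avg_S|r_j|^p,\qquad
\bar\sigma^p=\sigma_i^p+\avg_F\sigma_j^p+\avg_S\sigma_j^p,\\
D=\sup_{x\in\R,\;t\ge0}\Big|\Pr_{j\in S}[c_{ij}(x,z_j)>t]-\Pr_{j\in F}[c_{ij}(x,z_j)>t]\Big| .
\end{gather*}
These three quantities do not depend on the position $x$ that we try. For such a position, let
\[
\delta=|x-z_i|,\qquad s=\big||x|-a_i\big|,\qquad e_j=|x-z_j|-|z_i-z_j|,\qquad A(x)=\avg_Sc_{ij}(x,z_j).
\]
Thus $c_{ij}(x,z_j)=|r_j-e_j|^p$ and $|e_j|=\min\{\delta,\,|2z_j-x-z_i|\}$.

Let $\lambda=|\sgn(x)-\sgn(z_i)|\,a_i$. Suppose we replace $x,z_i,z_j$ by $\sgn(x)a_i$, $\sgn(z_i)a_i$, $\sgn(z_j)a_j$. Then $\delta$ becomes $\lambda$. So does $|e_j|$ for every $j\in F$, because $a_j\ge a_i$. Hence
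\begin{equation}\label{eq:flip}
|\delta-\lambda|\le s+\sigma_i,\qquad\big||e_j|-\lambda\big|\le s+\sigma_i+2\sigma_j\quad(j\in F).
\end{equation}
In particular, $\delta\le|r_j-e_j|+|r_j|+2(s+\sigma_i+\sigma_j)$. Taking $p$-th powers and averaging over $S$ shows that the surrogate notices every large move:
\begin{equation}\label{eq:notice}
\delta^p\le O\big(A(x)+s^p+\bar r^p+\bar\sigma^p\big).
\end{equation}

\begin{lemma}\label{lem:sample}
Let $g_j=|r_j-e_j|^p-|r_j|^p$. There is $\Gamma=\poly(1/\gamma)$, with $\Gamma\ge C_\gamma$, such that for every $x$,
\[
\avg_Fg_j-\avg_Sg_j\le O(\gamma)(\delta^p+\bar r^p)+\Gamma\big(D\bar r^p+\chi(s^p+\bar\sigma^p)\big).
\]
\end{lemma}

\begin{proof}
Let $K=((C_\gamma+1)/\gamma)^{1/p}$. We consider two cases.

\emph{Case 1: $\delta\ge K\bar r$.} By \eqref{eq:basic}, $\big|g_j-|e_j|^p\big|\le\gamma\delta^p+(C_\gamma+1)|r_j|^p$. So replacing $g_j$ by $|e_j|^p$ changes the left side by at most $2\gamma\delta^p+(C_\gamma+1)\bar r^p\le3\gamma\delta^p$.

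Suppose that $i$ is inner. As a function of $z_j$, the quantity $|e_j|^p$ lies in $[0,\delta^p]$, and its sublevel sets are intervals. Integrating over the levels and using regularity, its two averages differ by at most $\gamma\delta^p$.

Suppose that $i$ is outer. By \eqref{eq:basic} and \eqref{eq:flip}, $\big||e_j|^p-\lambda^p\big|\le\gamma\lambda^p+C_\gamma(s+\sigma_i+2\sigma_j)^p$, and $\lambda\le\delta+s+\sigma_i$. So the two averages differ by at most $O(\gamma)\delta^p+O(C_\gamma)(s^p+\bar\sigma^p)$.

\emph{Case 2: $\delta<K\bar r$.} Let $L=K\bar r/\gamma$, so that $\delta\le\gamma L\le L/2$. Write $|t|^p=\psi(t)+\omega(t)$, where $\psi(t)=\min\{|t|,L\}^p$. By the definition of $D$, the averages of $\psi(r_j-e_j)$ over $F$ and over $S$ differ by at most $DL^p$. The same holds for $\psi(r_j)$, which is the case $x=z_i$.

The difference $\omega(r_j-e_j)-\omega(r_j)$ vanishes unless $|r_j|\ge L/2$. In that case its absolute value is at most
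\[
p\delta(2|r_j|)^{p-1}\le p2^p(\delta/L)|r_j|^p=O(\gamma)|r_j|^p .
\]
So the left side is at most $2(K/\gamma)^pD\bar r^p+O(\gamma)\bar r^p$.
\end{proof}

Choose $\gamma\le\eta/4$ to be a small enough constant times $\eta$, and let $\theta=\eta/(2\Gamma)$.

\begin{lemma}\label{lem:err}
For a regular seed, $\Phi_i$ is a surrogate for $(i,F_i)$ with error
\[
\err_i=\eta n\sigma_i^p+O(\eta)f(\bar r^p+\bar\sigma^p)+O(\Gamma)f\big(D\bar r^p+\chi\bar\sigma^p\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, replacing $z_j$ by $\hat z_j$ changes $A(x)$ by at most $\gamma A(x)+\chi C_\gamma\bar\sigma^p$, and likewise for $A(z_i)$. We have $(1+\eta)(1-\gamma)\ge1+\eta/2$, $(1+\eta)(1+\gamma)\le1+2\eta$ and $A(z_i)\le\bar r^p$. Therefore
\[
\frac{\Phi_i(x)-\Phi_i(z_i)}{f}\ge A(x)-A(z_i)+\frac\eta2A(x)+\frac{\eta n}{f}(s^p-\sigma_i^p)-2\eta\bar r^p-4\chi\Gamma\bar\sigma^p .
\]
On the other hand, $\avg_Sg_j=A(x)-A(z_i)$. So Lemma~\ref{lem:sample}, \eqref{eq:notice} and the choice of $\gamma$ give
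\[
\frac{U_{i,F}(x)-U_{i,F}(z_i)}{f}=\avg_Fg_j\le A(x)-A(z_i)+\frac\eta2\big(A(x)+s^p+\bar r^p+\bar\sigma^p\big)+\Gamma\big(D\bar r^p+\chi(s^p+\bar\sigma^p)\big).
\]
The terms in $A$ agree in the two bounds. The coefficient of $s^p$ in the second is $\eta/2+\chi\Gamma$. This is at most $\eta n/f$, since $n/f\ge1$ always and $n/f\ge1/\theta$ when $\chi=1$. The remaining terms do not depend on $x$, and $\err_i$ covers them.
\end{proof}

\subsection{Bounding the Errors}

Now let the seed be uniform. We use the uniform convergence theorem~\cite{VC71}: for a set system of constant VC-dimension, the expected largest difference between true and empirical frequencies in $m$ independent samples is $O(\sqrt{\log m/m})$, and hence $O(m^{-1/3})$.

Intervals have constant VC-dimension. So do the sets in the definition of $D$, which are Boolean combinations of constantly many halfplanes in the coordinates $(z_j,d_{ij})$. The uniform distributions on $F_i$ and $F'_i$ are at total variation distance at most $\beta$. Choose $\beta\le\min\{\gamma/2,\eta/\Gamma\}$, and then $m\ge(\Gamma/\eta)^3$ large enough for what follows.

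The inner points use $\poly(1/\eta)$ distinct sets $F_i'$. By Markov's inequality and a union bound, the seed is regular with probability at least $3/4$.

Next, $\E[D]\le\beta+O(m^{-1/3})$. Changing one anchor changes $D$ by at most $1/m$, so a bound of the same form holds conditioned on any single anchor. Since $f_i'\ge f_i/2$, we get
\begin{gather*}
\E[f\bar r^p]\le3\sum_{j>i}|r_{ij}|^p,\qquad
\E[fD\bar r^p]\le O(\eta/\Gamma)\sum_{j>i}|r_{ij}|^p,\qquad
\E[f\bar\sigma^p]\le f\sigma_i^p+3\sum_j\sigma_j^p .
\end{gather*}

\paragraph{Completing the Proof}
There are at most $\theta n$ outer points, and each has $f\le\theta n$. Summing the expression for $\err_i$ over $i$ gives
\[
\E\Big[\sum_i\err_i\Big]\le O(\eta)\cost(z)+O(\eta+\Gamma\theta)\cdot n\sum_i\sigma_i^p=O(\eta)\,\opt ,
\]
where the last step is Theorem~\ref{thm:pre}. With probability at least $1/2$, the sum is at most twice its expectation. Hence some regular seed has total error $O(\eta)\opt$, which proves Theorem~\ref{thm:sur}. \qed

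\section{Sampling Procedure in Higher Dimension}\label{sec:high}

This section proves Theorem~\ref{thm:split}. Let $p\le2$, $N=|Z|$ and $W=W(Z)$. Put $w_i=\sum_{j\in Z}|r_{ij}|^p$, so that $\sum_iw_i\le2W$. Fix the good choice of $c$, $\rho$ and labels from Lemma~\ref{lem:labels}.

\subsection{Sensitivities and the Cut}

Call $\rho,2\rho,4\rho,\dots$ the \emph{scales}, stopping at the first one that is at least the diameter of $G$. There are $O(\Lambda)$ scales. For a scale $s$, let $H_s\subseteq\R^Z$ be the space of vectors
\[
h_j=\frac{\ell(z_j)}{s+\|z_j-z_c\|},\qquad\ell:\R^k\to\R\text{ affine}.
\]
It has dimension at most $k+1$. By Auerbach's lemma, it has a basis of vectors $h^1,h^2,\dots$ of unit $\ell_p$-norm in which the coefficients of every $h\in H_s$ are at most $\|h\|_p$ in absolute value. So $|h_j|^p\le\tau_j^s\|h\|_p^p$, where $\tau^s_j=(\sum_a|h^a_j|)^p$, and $\sum_j\tau_j^s\le(k+1)^p$. Put $\tau_j=\sum_s\tau_j^s$. Then $\sum_j\tau_j=O(\Lambda)$.

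Divide $[\rho,2\rho]$ into $4N$ equal intervals. At least $3N$ of their midpoints are at distance at least $\rho/(8N)$ from every label. For such a midpoint $R$, define
\[
Z_1=\{i\in Z:a_i<R\},\qquad Z_2=Z\setminus Z_1,\qquad g_i=|a_i-R|,\qquad\mu_i=1+\rho/g_i .
\]
Both parts have size at least $\beta_0N$. If $R$ is uniform among these midpoints, a harmonic sum gives $\E[\mu_i]=O(\log n)$ for every $i$. By Markov's inequality we can fix $R$ such that
\begin{equation}\label{eq:mu}
\sum_{j\in Z}\mu_j\tau_j\le T=O(\Lambda^2),\qquad\sum_{i\in Z}\mu_iw_i=O(\Lambda)\,W .
\end{equation}

The next lemma separates the effect of a move across the cut into a factor for each endpoint.

\begin{lemma}\label{lem:cross}
Let $i\in Z_1$, $x\in G$ and $e_j=\|x-z_j\|-\|z_i-z_j\|$. There is a vector $h=h(i,x)$ in one of the spaces $H_s$ such that $|h_j|\le2|e_j|$ for all $j\in Z$, and
\[
|e_j|^p\le O\big(\mu_i\mu_j\tau_j\|h\|_p^p+\sigma_i^p+\sigma_j^p\big)\qquad\text{for all }j\in Z_2 .
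\]
\end{lemma}

\begin{proof}
The function $\ell(t)=\|x-t\|^2-\|z_i-t\|^2$ is affine. Let $s$ be the least scale that is at least $\max\{\|x-z_c\|,\|z_i-z_c\|\}$, and let $h\in H_s$ correspond to $\ell$. With $D_j=\|x-z_j\|+\|z_i-z_j\|$, we have
\[
e_jD_j=\ell(z_j)=h_j\,(s+\|z_j-z_c\|).
\]
Since $D_j\le2(s+\|z_j-z_c\|)$, the first claim follows.

Let $j\in Z_2$. If $D_j\le\sigma_i+\sigma_j$, we are done because $|e_j|\le D_j$. Otherwise,
\[
g_i+g_j=a_j-a_i\le\|z_i-z_j\|+\sigma_i+\sigma_j\le2D_j .
\]
Moreover, $\|z_i-z_c\|\le a_i+\sigma_i\le2\rho+D_j$, and both $x$ and $z_j$ are within distance $D_j$ of $z_i$. Hence $s+\|z_j-z_c\|\le6(\rho+D_j)$, and
\[
|e_j|\le6|h_j|\Big(1+\frac\rho{D_j}\Big)\le12|h_j|\Big(1+\frac{\rho}{g_i+g_j}\Big)\le12|h_j|\sqrt{\mu_i\mu_j}.
\]
Finally, $(\mu_i\mu_j)^{p/2}\le\mu_i\mu_j$ because $p\le2$.
\end{proof}

\subsection{Anchors and Surrogates}

Choose a probability distribution $q$ on $Z$ whose values are multiples of $1/(4N)$ and satisfy
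\[
q_j\ge\frac14\Big(\frac{\mu_j\tau_j}{T}+\frac1N+\frac{\sigma_j^p}{\sum_l\sigma_l^p}\Big).
\]
The last term is omitted if its denominator is zero. Such a $q$ exists because the right sides sum to at most $3/4$. Draw anchors $j_1,\dots,j_m$ independently from $q$. For $v\in\R^Z$, let $\Est[v_j]=\frac1m\sum_lv_{j_l}/q_{j_l}$, which is an unbiased estimate of $\sum_jv_j$. For $i\in Z_1$, define
\[
\Phi_i(x)=\Est\big[\mathbf 1_{j\in Z_2}\,c_{ij}(x,z_j)\big]+\kappa\mu_i\,\Est\big[c_{ij}(x,z_j)\big].
\]
The second term is the penalty. Here $\kappa$ is a small constant times $\eta/\Lambda$. We also let $\gamma$ be a small constant times $\kappa/\Lambda^2$, and $m$ a large constant times $\Lambda/\gamma^6$.

The partition and the functions $\Phi_i$ are determined by the choice in Lemma~\ref{lem:labels}, the midpoint $R$, and the $m$ triples $(j_l,q_{j_l},z_{j_l})$. We enumerate all $\exp(\poly(\Lambda/\eta))$ possibilities and keep those with a balanced partition.

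\subsection{Bounding the Errors}

For $i\in Z_1$ and $x\in G$, take $e_j$ and $h$ from Lemma~\ref{lem:cross}. Put $\hat w_i=\Est[|r_{ij}|^p]$ and $v_j=\mathbf 1_{j\in Z_2}(|r_{ij}-e_j|^p-|r_{ij}|^p)$. The lemma and the choice of $q$ give
\begin{equation}\label{eq:B}
B:=\max_{j\in Z_2}\frac{|e_j|^p}{q_j}\le O\Big(T\mu_i\|h\|_p^p+N\sigma_i^p+\sum_l\sigma_l^p\Big).
\end{equation}

\begin{lemma}\label{lem:conc}
With probability at least $3/4$, the following hold for all $i\in Z_1$ and $x\in G$:
\[
\Est[c_{ij}(x,z_j)]\ge\tfrac1{16}\|h\|_p^p-\hat w_i,\qquad
\sum_jv_j-\Est[v_j]\le O(\gamma)(B+w_i+\hat w_i).
\]
\end{lemma}

\begin{proof}
There are $e^{O(\Lambda)}$ pairs $(i,x)$. Each event below fails with probability $\exp(-\Omega(m\gamma^6))$, so a union bound applies.

We have $|h_j|^p/q_j\le4T\|h\|_p^p$. By the Chernoff bound, $\Est[|h_j|^p]\ge\|h\|_p^p/2$ except with probability $\exp(-m/(32T))$. The first inequality then follows from
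\[
c_{ij}(x,z_j)\ge|e_j|^p/2-|r_{ij}|^p\ge|h_j|^p/8-|r_{ij}|^p .
\]

For the second, call $j\in Z_2$ \emph{wild} if $|r_{ij}|^p>\gamma^{-2}q_jw_i$. For every other $j$ we have $|v_j|/q_j\le3(B+\gamma^{-2}w_i)$. By Hoeffding's inequality, these indices contribute an error of at most $\gamma^3(B+\gamma^{-2}w_i)\le\gamma(B+w_i)$.

The wild indices have total probability at most $\gamma^2$ under $q$. By Hoeffding's inequality again, at most a $2\gamma^2$ fraction of the anchors is wild. By \eqref{eq:basic}, $|v_j|\le\gamma|r_{ij}|^p+O(1/\gamma)q_jB$. So the wild indices contribute at most $\gamma w_i+O(\gamma)B$ to $\sum_j|v_j|$, and at most $\gamma\hat w_i+O(\gamma)B$ to $\Est[|v_j|]$.
\end{proof}

\paragraph{Completing the Proof}
Assume the conclusion of Lemma~\ref{lem:conc}. Then
\begin{align*}
U_{i,Z_2}(x)-U_{i,Z_2}(z_i)&=\textstyle\sum_jv_j\le\Est[v_j]+O(\gamma)(B+w_i+\hat w_i),\\
\Phi_i(x)-\Phi_i(z_i)&\ge\Est[v_j]+\kappa\mu_i\big(\tfrac1{16}\|h\|_p^p-2\hat w_i\big).
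\end{align*}
In the bound \eqref{eq:B}, only the term in $\|h\|_p^p$ depends on $x$. The penalty absorbs it, since $O(\gamma T)\le\kappa/16$. So $\Phi_i$ is a surrogate for $(i,Z_2)$ with error
\[
\err_i=2\kappa\mu_i\hat w_i+O(\gamma)\Big(N\sigma_i^p+\sum_l\sigma_l^p+w_i+\hat w_i\Big).
\]
We have $\E[\hat w_i]=w_i$. By \eqref{eq:mu} and Lemma~\ref{lem:labels}, the expected sum of these expressions is $O(\kappa\Lambda+\gamma)W\le\eta W/2$. By Markov's inequality, some sample satisfies Lemma~\ref{lem:conc} and has total error at most $\eta W$. This proves Theorem~\ref{thm:split}. \qed

\section{Hardness for $p>2$}

This section proves Theorem~\ref{thm:hard}. Let $H$ be a simple graph on $[N]$, with $N\ge4$, whose best two-coloring has $b$ monochromatic edges. Bipartite graphs are solved directly, so we assume $b\ge1$. We first allow real dissimilarities.

\paragraph{The Construction}
Let $L=\poly(N)$ be large. Place vertex $v$ at $L(v,v^2,v^3)\in\R^3\subseteq\R^{k-1}$. Draw each edge as a segment, and divide it into equal pieces of length between $1/2$ and $1$. The vertices and division points are the \emph{sites}. Let $a_i\in\R^{k-1}$ be the location of site $i$.

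A vertex owns itself, and a division point is owned by the nearer endpoint of its segment, with ties broken arbitrarily. Two sites are \emph{twisted} if they lie on a common segment and have different owners. We set
\[
d_{ij}=\sqrt{\|a_i-a_j\|^2+4}\quad\text{for twisted pairs},\qquad d_{ij}=\|a_i-a_j\|\quad\text{for the other pairs}.
\]
The intended position of site $i$ is $(a_i,s_i)\in\R^k$, with a sign $s_i=\pm1$. A pair is \emph{violated} if it is twisted and has equal signs, or is not twisted and has different signs. At the intended positions only violated pairs cost anything. A violated pair with $\|a_i-a_j\|=t$ costs $(\sqrt{t^2+4}-t)^p\le(2/t)^p$.

We also add a \emph{frame}: $M$ copies of the origin, and $M$ copies of each of the first $k-1$ unit vectors. The dissimilarities of pairs involving the frame are the Euclidean distances between intended positions. They do not depend on the signs.

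\begin{lemma}
The instance has an embedding of cost $O(b)$.
\end{lemma}

\begin{proof}
Give each site the color of its owner in a best coloring. Pairs with the same owner are not violated. Twisted pairs are violated only on monochromatic edges. On one edge, at most $l$ twisted pairs are $l$ pieces apart. So such an edge costs at most $\sum_{l\ge1}l(4/l)^p=O(1)$, because $p>2$.

Now let $i$ and $j$ have different owners $u$ and $v$ and no common segment. Write $a_i-a_j=L\sum_w\beta_w(w,w^2,w^3)$ using barycentric coordinates. Then $\sum_w\beta_w=0$, and at most four coefficients are nonzero. Either $j$ has no weight on $u$, or $i$ has no weight on $v$. So some $|\beta_w|\ge1/2$. The inverse of a $4\times4$ Vandermonde matrix with distinct nodes in $[N]$ has entries bounded by $\poly(N)$. Hence $\|a_i-a_j\|\ge L/\poly(N)$.

There are $L\cdot\poly(N)$ sites, so all these pairs together cost at most $\poly(N)L^{2-p}$. This is at most $1$ for a suitable $L=\poly(N)$.
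\end{proof}

\begin{lemma}
For a suitable $M=\poly(N)$, an embedding of cost $t$ yields a coloring with at most $t$ monochromatic edges.
\end{lemma}

\begin{proof}
Let $P=\poly(N)$ bound the number of edges and all $\|a_i\|+1$. We may assume $t\le P$. By averaging, we can select one copy of each frame point so that all residuals among these copies, and between them and the sites, are at most $\zeta=(P/M)^{1/p}$ in absolute value.

Translate the selected origin to $0$. The Gram matrix of the other $k-1$ selected copies is within $O(\zeta)$ of the identity. After an orthogonal transformation, they lie in the hyperplane $x_k=0$, within $O(\zeta)$ of their intended positions. The distances from site $i$ to the selected copies determine its inner products with them up to $O(\zeta P)$. So its first $k-1$ coordinates are within $O(\zeta P)$ of $a_i$. The square of its last coordinate is then within $O(\zeta P^2)$ of $1$. For large $M$, every site is therefore within $0.1$ of $(a_i,s_i)$ for some sign $s_i$.

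Color each vertex by its sign. Along every segment, exactly one pair of consecutive sites is twisted. So every monochromatic edge contains a violated pair of consecutive sites. This pair has a residual of absolute value at least $\sqrt5-1-0.2>1$. Distinct edges give distinct pairs.
\end{proof}

Finally, let $n$ be the total number of points, and round all dissimilarities to multiples of $1/n^2$. This changes $\cost(x)^{1/p}$ by at most $1$ for every $x$. An $\alpha$-approximate embedding of the rounded instance thus has cost $O(\alpha b)$ in the original one, and yields a coloring with $O(\alpha b)$ monochromatic edges. Multiplying by $n^2$ gives polynomially bounded integers. This proves Theorem~\ref{thm:hard}. \qed

\end{document}
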